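\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}

\title[A local limit theorem for a balanced excited random walk]{A local limit theorem for a balanced excited random walk with vertical motion on return visits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a local limit theorem for the balanced excited random walk $M(3,2,1)$, which moves horizontally when it leaves a vertex of $\ZZ^3$ for the first time and vertically otherwise. Its return probability at time $2t$ has order $t^{-3/2}$. The expected number of visits to a distant vertex $x$ is asymptotic to the Green function of a nondegenerate Brownian motion, and so has order $1/|x|$. The previous bound, due to Peres and Qin, was logarithmic. We also show that the walk scales to this Brownian motion and that its range obeys a strong law with a positive limit. All results hold when the first departure is horizontal with any fixed positive probability.
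\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
In the balanced excited random walk $M(d,d_1,d_2)$ on $\ZZ^d$, a step is a simple random walk step in the first $d_1$ coordinates if the current vertex has not been left before, and in the last $d_2$ coordinates otherwise. Benjamini, Kozma and Schapira \cite{BKS} introduced the case $d_1+d_2=d$, and Camarena, Panizo and Ram\'irez \cite{CPR} the case $d_1+d_2>d$. These walks are martingales, but this says little about their returns. An adapted choice among centered step laws can produce recurrence in dimension three \cite{PPS}.

Transience was conjectured in \cite{BKS} for $M(3,1,2)$ and $M(3,2,1)$. Peres, Schapira and Sousi \cite{PSS} proved it for the first walk, and Peres and Qin \cite{PQ} for the second. Qin \cite{Q3} settled the remaining cases with $d\ge3$. In the plane, he also proved recurrence and range asymptotics for $M(2,1,2)$ \cite{Q2}.

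The known estimates for $M(3,2,1)$ are much weaker than those for simple random walk. Let $G(x)$ be the expected number of visits to $x$, and $R_t$ the number of vertices visited before time $t$. Peres and Qin showed that for every $a>0$,
\begin{equation}\label{eq:old}
 G(x)\le\frac{C_a}{[\log(2+|x|)]^a},\qquad
 R_t\ge\frac{ct}{(\log t)^{3/2}(\log\log t)^3}\quad\text{eventually, a.s.}
\end{equation}
We are not aware of an earlier polynomial bound on $G$, or of a scaling limit for this walk.

\subsection{Main results}
We work with the family studied in \cite{PQ}. Call $\pm e_1,\pm e_2$ \emph{planar} steps and $\pm e_3$ \emph{vertical} steps, and fix $\theta\in(0,1]$. The walk $S$ starts at $0$. When it leaves a vertex for the first time, it takes a uniform planar step with probability $\theta$. In all other cases it takes a uniform vertical step. Thus $\theta=1$ is $M(3,2,1)$ and $\theta=2/3$ is $M(3,3,1)$. We write $|x|$ for the supremum norm, and $x\equiv t$ if $x_1+x_2+x_3+t$ is even.

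\begin{theorem}\label{thm:main}
For every $\theta\in(0,1]$ there is $\rho\in(0,1)$ with the following properties. Let
\[
 \Sigma=\diag(\theta\rho/2,\ \theta\rho/2,\ 1-\theta\rho),
\]
and let $\phi_t$ be the centered Gaussian density with covariance $t\Sigma$.
\begin{enumerate}
\item[(a)] For all $t\ge1$ and $x\in\ZZ^3$,
\[
 \PP(S_t=x)\le Ct^{-3/2}e^{-c|x|^2/t}.
\]
For every $M\ge1$ there is $c_M>0$ such that $\PP(S_t=x)\ge c_Mt^{-3/2}$ for all large $t$ and all $x\equiv t$ with $|x|\le M\sqrt t$. In particular, $\PP(S_{2t}=0)$ has order $t^{-3/2}$.
\item[(b)] As $\min\{t,|x|\}\to\infty$ with $x\equiv t$,
\[
 \PP(S_t=x)=2\phi_t(x)+o(t^{-3/2}).
\]
\item[(c)] As $|x|\to\infty$,
\[
 G(x)=\frac{1+o(1)}{2\pi\sqrt{\det\Sigma}\,\sqrt{x^{\mathsf T}\Sigma^{-1}x}}.
\]
\end{enumerate}
\end{theorem}

The constant $\rho$ is the growth rate of the range.

\begin{theorem}\label{thm:range}
Almost surely $R_t/t\to\rho$, and $\EE|R_t/t-\rho|\le Ce^{-c(\log t)^{1/3}}$. The processes $(n^{-1/2}S_{\lfloor nu\rfloor})_{u\ge0}$ converge in law to Brownian motion with covariance $\Sigma$.
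\end{theorem}

Both bounds in \eqref{eq:old} are thus replaced by asymptotic formulas. We have no closed expression for $\rho$. For a fixed vertex $x$ we determine the order of $\PP(S_t=x)$, but not a limiting constant.

\subsection{Why defocusing does not give the exponent}
The proofs in \cite{PSS,PQ} reveal the planar path and treat the height as a martingale with variance between two bounds $\lambda$ and $B$. Each dyadic scale then gains a factor $1-c\sqrt{\lambda/B}$, and in \cite{PQ} the ratio $B/\lambda$ is a power of $\log t$. For Theorem \ref{thm:main} we need the variance itself, with an error that is summable over scales and uniform over a class of pasts. We obtain it by showing that the walk forgets its past. The argument does not rely on the transience theorem of \cite{PQ}. From that paper we take a construction of the walk and some elementary estimates, recalled in Section \ref{sec:basic}.

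\subsection{Outline of the proof}
The first step is Lemma \ref{lem:l2}: whatever the past, the expected occupation measure of the next $t$ steps, restricted to new vertices, has $\ell^2$ norm at most $Ct^{1/4}(\log t)^{1/2}$. It follows that the walk rarely comes close to its distant past. The lemma plays the role of Krylov's estimates for controlled diffusions \cite[Chapter 2]{Kr}. It starts from a linear identity for expected numbers of departures. Identities of this kind are used by Qin \cite{Q3}, who traces them to Kalikow, and a different Fourier bound on a quadratic form appears in \cite{Q2}.

The recent past is removed by local cut times of the planar projection, which exist by a theorem of Lawler \cite{La}. Most waiting times between new vertices then agree with a stationary sequence having a short range of dependence. This proves Theorem \ref{thm:range} in Section \ref{sec:range}. Cut times of a projection were used for decoupling by Bolthausen, Sznitman and Zeitouni \cite{BSZ}. Their projection is transient, while ours is recurrent and has only local cut times.

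In Section \ref{sec:gauss} we compare the walk with $\phi_t$ by Lindeberg's method. This gives the upper bounds and a version of (b) averaged over a large fixed scale. Section \ref{sec:local} removes the averaging. Shortly before reaching $x$, the walk is likely to cross some slab only once, and rearranging its steps in the slab shifts the endpoint. At scale $r$ such a slab has probability at least $c/\log r$, as for points of increase of a random walk \cite{Pe}, and these bounds have a divergent sum. We organize the crossings by successive attempts, in the manner of Sznitman and Zerner \cite{SZ}.

\section{Notation and preliminary estimates}

\subsection{The process and basic estimates}\label{sec:basic}
Constants $c,C>0$ depend on $\theta$ and on their subscripts, and may vary between occurrences. The symbol $\eps(k)$ stands for $C\exp(-c(\log k)^{1/3})$, again with varying constants, so that $\sum_{j\ge k}\eps(j)/j\le\eps(k)$. An event has \emph{overwhelming probability} in $k$ if it fails with probability $O(k^{-p})$ for every $p$. We put $Q(x,r)=\{y:|y-x|\le r\}$. A \emph{column} is a set $\{v\}\times\ZZ$, and $\ell(A)$ is the largest number of vertices of $A$ in one column.

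A \emph{state} is a pair $(A,y)$ with $A\subset\ZZ^3$ finite and $y\in\ZZ^3$. Under $\PP_{A,y}$ the walk starts at $y$ and regards $A$ as already visited. Put
\[
 \cR_t=A\cup\{S_s:s<t\},\qquad R_t=|\cR_t\setminus A|.
\]
Following \cite{PQ}, we call the vertices of $\cR_t$ \emph{consumed} and the others \emph{fresh}. We call $t$ a \emph{discovery time} if $S_t$ is fresh. The pair $(\cR_t,S_t)$ is a Markov chain with natural filtration $(\FF_t)$, and $\PP=\PP_{\varnothing,0}$.

The walk is a martingale with predictable covariation
\begin{equation}\label{eq:cov}
 \diag(\theta R_t/2,\ \theta R_t/2,\ t-\theta R_t),
\end{equation}
and Azuma's inequality gives
\begin{equation}\label{eq:azuma}
 \PP_{A,y}\Bigl(\max_{s\le t}|S_s-y|\ge r\Bigr)\le6e^{-r^2/(2t)}.
\end{equation}
As in \cite{PQ}, a reversal forces a vertical step. At a discovery time $s$,
\begin{equation}\label{eq:reversal}
 \PP_{A,y}\bigl(S_{s+1}=S_s+e_1\in\cR_s\ \text{ or }\ S_{s+2}=S_s\in\cR_{s+2}\bigm|\FF_s\bigr)\ge\theta^2/16.
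\end{equation}

We use the construction of \cite[Section 2.1]{PQ}, with a separate vertical walk for each discovery. Let $(Y_j,\xi_j)_{j\in\ZZ}$ be independent pairs. The vector $Y_j\in\ZZ^2$ has law $\nu$, which gives mass $1-\theta$ to $0$ and $\theta/4$ to each unit vector, and $\xi_j$ is an independent simple random walk on $\ZZ$. Write $\tau_0<\tau_1<\cdots$ for the discovery times, $W_j=S_{\tau_j}$, and $U_j$ for the planar projection of $W_j$. Until $\tau_0$ the walk follows $\xi_0$ vertically. From $W_{j-1}$, which now becomes consumed, it takes the step $Y_j$ if $Y_j\ne0$. It then follows the increments of $\xi_j$ vertically until it stands at a fresh vertex.

Thus $U_j-U_{j-1}=Y_j$. The waiting time $\Delta_j=\tau_j-\tau_{j-1}\ge1$ is the exit time of $\xi_j$ from an interval of consumed heights, plus $\ind_{\{Y_j\ne0\}}$. If the interval has at most $m$ sites, the exit time exceeds $n(m+1)^2$ with conditional probability at most $4^{-n}$. The number of vertices consumed in a column is a local time of $U$. The standard local time bound \cite[Lemma 2.2]{PQ} therefore gives
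\begin{equation}\label{eq:column}
 \PP_{A,y}\bigl(\ell(\cR_{\tau_n}\setminus A)\ge m\bigr)\le C(n+1)^2e^{-cm/\log(n+2)}.
\end{equation}
Since $\tau_n\ge n$, the same bound holds for $\cR_n$.

\subsection{Cut times of the planar walk}
Let $V$ be planar simple random walk. An index $i<n$ is a \emph{cut time} of $V[0,n]$ if $V[0,i]\cap V[i+1,n]=\varnothing$. Lawler \cite{La} proved that
\begin{equation}\label{eq:lawler}
 \begin{gathered}
 \PP\bigl(V[0,n]\cap V[n+1,2n]=\varnothing\bigr)\le Cn^{-\zeta},\\
 \PP\bigl(V[0,n]\text{ has at least }cn^{1-\zeta}\text{ cut times}\bigr)\ge c,
 \end{gathered}
\end{equation}
where $\zeta$ is the intersection exponent. Its value is $5/8$ \cite{LSW}, but we use only that $\zeta<1$. From here to the end of Section \ref{sec:range}, $k$ is a large integer and
\[
 L=\log k,\qquad K=\lceil\exp(L^{1/3})\rceil.
\]

\begin{lemma}\label{lem:cut}
Let $V$ be a walk with step law $\nu$. With probability at least $1-\eps(k)$ there are a power of two $s\le k^{1/4}$ and an index $1\le i\le s$ with $V[0,i]\cap V[i+1,Ks]=\varnothing$.
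\end{lemma}

\begin{proof}
First let $V$ be simple. We claim that for some $\eta>0$, all large $n$ and all integers $M\ge4$,
\begin{equation}\label{eq:onescale}
 \PP\bigl(\exists\,1\le i\le n:\ V[i+1,Mn]\text{ avoids }V[0,i]\cup Q(0,\eta\sqrt n)\bigr)\ge c/\log M.
\end{equation}
By the first bound in \eqref{eq:lawler}, the mean number of cut times within $\delta n$ of the ends of $[0,n]$ is $O((\delta n)^{1-\zeta})$. The second bound then gives $\delta,c_1>0$ such that, with probability at least $c_1$, some cut time splits $V[0,n]$ into two parts of at least $\delta n$ steps each.

By Donsker's theorem we can choose a small $\eta$ so that the following hold with probability at least $1-c_1/2$.
\begin{enumerate}
\item[(i)] The diameter of $V[0,n]$ is at most $\sqrt n/\eta$.
\item[(ii)] Both $|V_l|$ and $|V_{n-l}-V_n|$ exceed $\eta\sqrt n$ for $\delta n\le l\le n$.
\item[(iii)] For every $i<n$, the first coordinate $V^1$ has maxima on $[0,i]$ and $[i+1,n]$ that differ by at least $2\eta\sqrt n$, or minima that do.
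\end{enumerate}
For (iii) we use that linear Brownian motion attains its maximum and its minimum at unique and distinct times. These conditions are invariant under reflection and time reversal. So with probability at least $c_1/8$ they hold together with a cut time as above for which the maximum of $V^1$ on the second part is the larger by $2\eta\sqrt n$.

Let $\sigma$ be the first time $u$ such that $V[0,u]\subset Q(0,\sqrt n/\eta)$ and, for some $1\le i<u$, the path $V[i+1,u]$ avoids $V[0,i]\cup Q(0,\eta\sqrt n)$ and $V^1_u\ge\max_{l\le i}V^1_l+2\eta\sqrt n$. We have shown that $\PP(\sigma\le n)\ge c_1/8$. After $\sigma$, with probability at least $c$, the first coordinate reaches $3\sqrt n/\eta$ before decreasing by $\eta\sqrt n/2$. With probability at least $c/\log M$ the walk then reaches distance $M\sqrt n/\eta$ before hitting $Q(0,\sqrt n/\eta)$ \cite[Proposition 6.4.1]{LL}. With probability at least $1/2$ it avoids this square for $Mn$ further steps. This proves \eqref{eq:onescale}.

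Put $n_a=K^{3a}$ and $m_a=K^2(n_1+\dots+n_a)$. There are at least $cL^{2/3}$ indices $a\ge1$ with $n_a\le k^{1/5}$. For each, apply \eqref{eq:onescale} with $n=n_a$ and $M=K^2$ to the increments in $[m_{a-1},m_a]$. These trials are independent and succeed with probability at least $cL^{-1/3}$, so all fail with probability at most $\eps(k)$. Since $m_{a-1}\le2n_a/K$, with overwhelming probability $V[0,m_{a-1}]$ has diameter at most $\eta\sqrt{n_a}$ for every $a$. A success then gives $1\le i\le2n_a$ with $V[0,i]\cap V[i+1,K^2n_a]=\varnothing$.

For step law $\nu$, apply this to the sequence of nonzero steps. With overwhelming probability the first $2n_a+1$ of them take at most $5n_a/\theta$ units of time, for every $a$. Take the power of two $s\in[5n_a/\theta,10n_a/\theta)$, so that $Ks\le K^2n_a$, and cut just before the $(i+1)$st nonzero step.
\end{proof}

\section{Occupation estimates and the range}\label{sec:range}

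\subsection{An occupation bound}

\begin{lemma}\label{lem:l2}
For every state $(A,y)$, every $t\ge2$ and every $\Gamma\subset\ZZ^3$,
\[
 \EE_{A,y}\,\#\{s<t:S_s\in\Gamma\setminus\cR_s\}\le C|\Gamma|^{1/2}t^{1/4}(\log t)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $q=1-1/t$ and
\[
 h(x)=\sum_{s\ge0}q^s\,\PP_{A,y}(S_s=x,\ S_{s+1}-S_s\text{ is planar}).
\]
Define $g(x)$ in the same way with vertical steps. Both functions are summable. Let $\widehat h(\omega)=\sum_xh(x)e^{i\omega\cdot x}$, $\alpha=(\cos\omega_1+\cos\omega_2)/2$ and $\beta=\cos\omega_3$. Decomposing $h+g$ according to the preceding step gives
\[
 (1-q\alpha)\widehat h+(1-q\beta)\widehat g=e^{i\omega\cdot y}.
\]
Since $4\operatorname{Re}(a\bar b)\le|a+b|^2$ for complex $a,b$, we obtain
\[
 \operatorname{Re}\bigl(\widehat h\,\overline{\widehat g}\bigr)\le\frac1{4(1-q\alpha)(1-q\beta)}.
\]
By \eqref{eq:reversal}, $h(x)\le C(g(x)+g(x+e_1))$. Parseval's identity now yields
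\begin{align*}
 \sum_xh(x)^2&\le C\sum_x\bigl(h(x)+h(x+e_1)\bigr)\bigl(g(x)+g(x+e_1)\bigr)
 =C\int_{[-\pi,\pi]^3}|1+e^{i\omega_1}|^2\operatorname{Re}\bigl(\widehat h\,\overline{\widehat g}\bigr)\,d\omega\\
 &\le C\int_{[-\pi,\pi]^2}\frac{d\omega_1\,d\omega_2}{t^{-1}+\omega_1^2+\omega_2^2}
 \int_{-\pi}^\pi\frac{d\omega_3}{t^{-1}+\omega_3^2}\le C\sqrt t\,\log t.
\end{align*}
As $q^s\ge1/4$ for $s<t$, the expectation in the lemma is at most $(4/\theta)\sum_{x\in\Gamma}h(x)$. Apply Cauchy--Schwarz.
\end{proof}

\subsection{The distant past}
Suppose that $\ell(A)\le L^4$, and put $T=\lceil2kL^{11}\rceil$. Let $\Omega_k$ be the event that
\[
 \max\{\tau_0,\Delta_1,\dots,\Delta_k\}\le L^{11}
 \quad\text{and}\quad
 |S_u-S_{u'}|\le L\sqrt{|u-u'|}\quad\text{for all }u,u'\le T.
\]
By \eqref{eq:column}, with overwhelming probability no column contains more than $2L^4$ vertices of $\cR_{\tau_k}$. The exit time bound and \eqref{eq:azuma} then show that $\Omega_k$ has overwhelming probability, uniformly in $(A,y)$. On $\Omega_k$ we have $\tau_k<T$.

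\begin{lemma}\label{lem:far}
Let $\ell(A)\le L^4$, $1\le s\le k^{1/4}$ and $r=L^7\sqrt s$. Let $N_s$ count the indices $j\le k$ for which $W_j$ is within distance $r$ of $A\cup\{W_i:i<j-Ks\}$. Then $\EE_{A,y}[N_s;\Omega_k]\le k\eps(k)$.
\end{lemma}

\begin{proof}
On $\Omega_k$ the walk stays in $Q(y,L\sqrt T)$ until time $T$. At most $CTL^6r^3$ vertices of this cube are within distance $r$ of $A$. By Lemma \ref{lem:l2}, they contribute at most $CT^{3/4}r^{3/2}L^4\le k^{15/16}L^C$.

Next suppose that $|W_j-W_i|\le r$ with $i<j-Ks$. Let $m$ be the power of two with $m\le\tau_j-\tau_i<2m$, and put $b=\lfloor\tau_j/m\rfloor$. Then $Ks/2\le m\le T$ and $(b-2)m\le\tau_i\le bm$. Hence $W_j$ lies in the $r$-neighborhood $\Gamma_{m,b}$ of $\{S_u:(b-2)m\le u\le bm,\ u\ge0\}$, a set determined by $\FF_{bm}$.

We have $r^2\le m$. Splitting the time interval into pieces of length at most $r^2$ shows that, on $\Omega_k$,
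\[
 |\Gamma_{m,b}|\le C(m/r^2)(Lr)^3=CmrL^3.
\]
When this bound holds, Lemma \ref{lem:l2} at time $bm$ bounds the conditional mean number of discoveries in $\Gamma_{m,b}$ during $[bm,(b+1)m)$ by $CmL^2(r^2/m)^{1/4}$. Summing over $b\le T/m$ and then over $m$ gives $CTL^2(L^{14}/K)^{1/4}\le k\eps(k)$.
\end{proof}

\subsection{The law of large numbers}

\begin{proposition}\label{prop:lln}
There is $\rho\in(0,1)$ such that, for every state with $\ell(A\cap Q(y,k))\le(\log k)^4$,
\[
 \EE_{A,y}|R_k-\rho k|\le k\eps(k).
\]
\end{proposition}

\begin{proof}
The first $k$ steps stay in $Q(y,k)$, so we may assume that $\ell(A)\le L^4$. For each $j$, consider the reversed walk $V_l=-(Y_j+\dots+Y_{j-l+1})$. If it has a pair $(s,i)$ as in Lemma \ref{lem:cut}, select the lexicographically first one. Run a new walk, with no vertex consumed initially, using $(Y_l,\xi_l)$ for $j-i<l\le j$. Let $\Delta_j^*$ be the minimum of $L^{11}$ and the last waiting time of this new walk. If there is no such pair, put $\Delta_j^*=0$.

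The sequence $(\Delta_j^*)$ is stationary, and $\Delta_j^*$ depends only on the variables with indices in $(j-Kk^{1/4},j]$. Its mean $\mu_k$ does not depend on $(A,y)$, and
\begin{equation}\label{eq:var}
 \operatorname{Var}(\Delta_1^*+\dots+\Delta_n^*)\le Ck^{5/4}KL^{22}\qquad(n\le k).
\end{equation}

Suppose that $\Omega_k$ holds, that $Kk^{1/4}<j\le k$, that a pair $(s,i)$ was selected, and that $j$ is not counted by $N_s$. During $[\tau_{j-i},\tau_j]$ the walk stays within distance $L\sqrt{sL^{11}}\le L^7\sqrt s$ of $W_j$. It therefore avoids $A$ and all $W_l$ with $l<j-Ks$. It also stays in the columns $U_{j-i},\dots,U_j$, which by the choice of $(s,i)$ contain no $W_l$ with $j-Ks\le l<j-i$. So it avoids $\cR_{\tau_{j-i}}$ altogether and is a translate of the new walk. Thus $\Delta_j=\Delta_j^*$.

By Lemmas \ref{lem:cut} and \ref{lem:far}, with a sum over the $O(L)$ values of $s$,
\[
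 \EE_{A,y}\bigl[\#\{1\le j\le k:\Delta_j\ne\Delta_j^*\};\Omega_k\bigr]\le k\eps(k).
\]
On $\Omega_k$ each discrepancy is at most $L^{11}$, a factor absorbed by $\eps(k)$. Markov's inequality and \eqref{eq:var} give
\begin{equation}\label{eq:tau}
 \PP_{A,y}\bigl(|\tau_n-n\mu_k|>k\eps(k)\bigr)\le\eps(k)\qquad(0\le n\le k).
\end{equation}

Take $A=\varnothing$ and $n=k$, and compare \eqref{eq:tau} for $k$ and for $k'\in[k,2k]$. This gives $|\mu_k-\mu_{k'}|\le\eps(k)$. Summing over dyadic scales, $\mu_k$ has a finite limit $\mu$, and $|\mu_k-\mu|\le\eps(k)$. Also $\mu\ge1$, since $\tau_n\ge n$. Put $\rho=1/\mu$. We have $R_k\le n$ exactly when $\tau_n\ge k$. Hence \eqref{eq:tau} and $0\le R_k\le k$ give the asserted bound.

Finally, by \eqref{eq:reversal}, among any three consecutive times at least one is not a discovery time with probability at least $\theta^2/16$. So $\rho\le1-\theta^2/48$.
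\end{proof}

\begin{corollary}\label{cor:clt}
Let $(A_n,y_n)$ be states with $\ell(A_n\cap Q(y_n,n^2))=o((\log n)^4)$. Under $\PP_{A_n,y_n}$, the process $n^{-1/2}(S_{\lfloor nu\rfloor}-y_n)$ converges in law to Brownian motion with covariance $\Sigma$.
\end{corollary}

\begin{proof}
For each $u$, Proposition \ref{prop:lln} shows that \eqref{eq:cov} at time $\lfloor nu\rfloor$, divided by $n$, tends to $u\Sigma$ in probability. The increments are bounded, so the martingale invariance principle \cite[Theorem 7.1.4]{EK} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
Only the almost sure limit remains. For each $\delta>0$, the numbers $\eps(k)$ are summable along $k=\lfloor(1+\delta)^n\rfloor$. Use Borel--Cantelli and the monotonicity of $R_t$, and let $\delta\to0$.
\end{proof}

\section{Comparison with the Gaussian kernel}\label{sec:gauss}

Fix a target $x$. For a walk started at $y$, put
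\[
 \psi(u)=(u+|x-y|^2)^{-3/2}.
\]
We can apply Proposition \ref{prop:lln} near $x$ as long as no column there is too full. Define the events
\begin{align*}
 \GG_t(w)&=\bigl\{\ell(\cR_t\cap Q(x,r))\le(\log r)^3\text{ for all powers of two }r\ge w\bigr\},\\
 \HH_t(w)&=\bigl\{\ell((\cR_t\setminus A)\cap Q(x,r))\le\tfrac14(\log r)^3\text{ for all powers of two }r\ge w\bigr\}.
\end{align*}
Both decrease in $t$ and increase in $w$. Call $A$ \emph{admissible} for $x$ if $\ell(A\cap Q(x,r))\le\frac12(\log r)^3$ for all powers of two $r\ge4$. In that case $\HH_t(w)\subset\GG_t(w)$ for $w\ge4$. Every set with $\ell(A)\le1$ is admissible.

Throughout this section $w\ge w_*$, where $w_*$ is a large constant fixed in the proof of Lemma \ref{lem:good}.

\subsection{Paths that leave the columns sparse}

\begin{lemma}\label{lem:blocks}
For every $t\ge0$ there are times $t=t_0>\dots>t_n=0$ and numbers $\delta_i,\delta_i'\ge0$ with the following properties. Put $w_i=w+t-t_i$. For every initial state and $1\le i\le n$,
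\[
 \bigl|\EE_{A,y}[\phi_{w_{i-1}}(S_{t_{i-1}}-x)\mid\FF_{t_i}]-\phi_{w_i}(S_{t_i}-x)\bigr|
 \le\bigl(\delta_i+\delta_i'\ind_{\GG_{t_i}(w_i)^c}\bigr)\phi_{2w_i}(S_{t_i}-x).
\]
Moreover, $\sum_i\delta_i\le\eps(w)$ and $\sum_i\delta_i'w_i^{-2}\le Cw^{-2}$.
\end{lemma}

\begin{proof}
Take $t_i=\max\{t_{i-1}-\lceil w_{i-1}^{1/10}\rceil,0\}$. Fix $i$, write $u=w_{i-1}$ and $k=t_{i-1}-t_i$, and let $(A',y')$ be the state at time $t_i$. For $u\le u'\le u+k$ and $|y''-y'|\le k$, the spatial derivatives of $\phi_{u'}$ of order $b\le4$ at $y''-x$ are at most $Cu^{-b/2}\phi_{3u/2}(y'-x)$. Taylor's formula, \eqref{eq:cov} and the heat equation $\partial_u\phi_u=\frac12\sum_j\Sigma_{jj}\partial_j^2\phi_u$ therefore bound the left side by
\[
 C\bigl(u^{-1}|\EE_{A',y'}R_k-\rho k|+k^3u^{-3/2}\bigr)\phi_{3u/2}(y'-x).
\]
This is always at most $C(k/u)\phi_{2w_i}(y'-x)$, and we take $\delta_i'=Ck/u$. For the last block, which may be short, we take $\delta_n=\delta_n'\le Cw^{-9/10}$.

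For the other blocks we take $\delta_i=k\eps(u)/u$. If $|y'-x|>u$, this is enough because $\phi_{3u/2}(y'-x)\le Ce^{-cu}\phi_{2w_i}(y'-x)$. If $|y'-x|\le u$ and $\GG_{t_i}(w_i)$ holds, then $\ell(A'\cap Q(y',k))\le(\log4u)^3\le(\log k)^4$, and Proposition \ref{prop:lln} applies. The two sums are bounded by comparison with integrals.
\end{proof}

\begin{lemma}\label{lem:good}
For every state and every $t\ge0$, $\EE_{A,y}[\phi_w(S_t-x);\GG_t(w)]\le C\psi(t+w)$.
\end{lemma}

\begin{proof}
Write $m(t,w)$ for the left side. Fix a horizon $T$, and let $M$ be the supremum of $m(t,w)/\psi(t+w)$ over $t\le T$ and $w\ge w_*$. It is finite, since $m(t,w)\le Cw^{-3/2}$. We have $\GG_{t_{i-1}}(w_{i-1})\subset\GG_{t_i}(w_i)\subset\GG_{t_i}(2w_i)$. So Lemma \ref{lem:blocks} gives
\[
 m(t_{i-1},w_{i-1})\le m(t_i,w_i)+\delta_im(t_i,2w_i)\le m(t_i,w_i)+\delta_iM\psi(t+w).
\]
Also $m(0,t+w)\le\phi_{t+w}(y-x)\le C\psi(t+w)$. Summing over $i$ yields $M\le C+\eps(w_*)M$. Choose $w_*$ with $\eps(w_*)\le1/2$.
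\end{proof}

We record two consequences, valid for every state. Taking $w=r^2$ gives
\begin{equation}\label{eq:cube}
 \PP_{A,y}(S_t\in Q(x,r),\ \GG_t(r))\le Cr^3\psi(t+r^2)\qquad(r\ge w_*).
\end{equation}
Next, for $D\ge2$ and $t\ge1$,
\begin{equation}\label{eq:exit}
 \PP_{A,y}\Bigl(S_t=x,\ \GG_t(w),\ \max_{s\le t}|S_s-x|\ge D\Bigr)\le C_wD^{-3}e^{-cD^2/t}.
\end{equation}
Indeed, after first being at distance at least $D$ from $x$, the walk must enter $Q(x,D/2)$ within $t$ steps. Bound this probability by \eqref{eq:azuma}, and apply \eqref{eq:cube} with $r=w$ at the entrance time.

\subsection{Paths that fill a column}

\begin{lemma}\label{lem:bad}
If $A$ is admissible for $x$, then $\EE_{A,y}[\phi_{2w}(S_t-x);\HH_t(w)^c]\le Cw^{-2}\psi(t+w)$. In particular,
\begin{equation}\label{eq:bad}
 \PP_{A,y}(S_t\in Q(x,\sqrt w),\ \HH_t(w)^c)\le Cw^{-1/2}\psi(t+w).
\end{equation}
\end{lemma}

\begin{proof}
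Split according to the largest power of two $r\ge w$ at which the inequality defining $\HH_t$ fails. Then $\GG_s(2r)$ holds for all $s\le t$. Put $m=\lfloor(\log r)^3/8\rfloor$. Let $\sigma_0$ be the first visit to $Q(x,r)$, and for $j=1,2$ let
\[
 \sigma_j=\inf\bigl\{s>\sigma_{j-1}:\ell\bigl((\cR_s\setminus\cR_{\sigma_{j-1}})\cap Q(x,r)\bigr)\ge m\bigr\}.
\]
Some column gains more than $2m$ vertices in $Q(x,r)$, so $\sigma_2\le t$. At each of these three times the walk is in $Q(x,2r)$. Put
\begin{gather*}
 a_0(s)=Cr^3\psi(s+1),\qquad a(s)=Cr^3(s+1)^{-3/2},\\
 b(s)=\min\bigl\{a(s),\ C(s+1)^2e^{-cm/\log(s+2)}\bigr\}.
\end{gather*}
Apply the Markov property at $\sigma_0,\sigma_1,\sigma_2$. Use \eqref{eq:cube} for the first time interval, \eqref{eq:cube} and \eqref{eq:column} for the next two, and Lemma \ref{lem:good} with $\phi_{2w}\le r^{3/2}\phi_{2r}$ for the last. The contribution of $r$ is then at most the convolution $(a_0*b*b*a)(t)$.

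Splitting at $s=r^{32}$ shows that $\|b\|_1\le Cr^{-13}$, while $\|a_0\|_1,\|a\|_1\le Cr^3$. If $t\le|x-y|^2$, then $\sup a_0\le Cr^3\psi(t+1)$. Otherwise one of the four intervals has length at least $t/4$, and its factor is at most $Cr^3\psi(t+1)$. In both cases we sum the other three factors, at least one of which is $b$. The contribution of $r$ is thus at most $Cr^{-4}\psi(t+1)$. Sum over $r$ and use $\psi(t+1)\le w^{3/2}\psi(t+w)$.
\end{proof}

\begin{proposition}\label{prop:smooth}
If $A$ is admissible for $x$, then for all $t\ge0$,
\begin{gather}
 \PP_{A,y}(S_t=x)\le C\psi(t+1),\qquad \EE_{A,y}\phi_w(S_t-x)\le C\psi(t+w),\label{eq:upper}\\
 \bigl|\EE_{A,y}\phi_w(S_t-x)-\phi_{t+w}(y-x)\bigr|\le\eps(w)\psi(t+w).\label{eq:meso}
\end{gather}
\end{proposition}

\begin{proof}
The second bound in \eqref{eq:upper} follows from Lemmas \ref{lem:good} and \ref{lem:bad}, and the first follows by taking $w=w_*$. For \eqref{eq:meso}, take expectations in Lemma \ref{lem:blocks} and sum. By \eqref{eq:upper} and Lemma \ref{lem:bad}, the $i$th term is at most $C(\delta_i+\delta_i'w_i^{-2})\psi(t+w)$.
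\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}(a)]
We may take $t$ large. If $|x|^2\le t$, use \eqref{eq:upper}. If $|x|^2\ge12t\log t$, use \eqref{eq:azuma}. In the remaining case, let $\sigma$ be the first time with $|S_\sigma|\ge|x|/2$. The set $\cR_\sigma$ misses $Q(x,|x|/3)$. On $\{\sigma\le t\}$ it is therefore admissible for $x$, unless $\ell(\cR_t)>\frac12(\log(\sqrt t/3))^3$. By \eqref{eq:column} this exception has probability $O(t^{-15})$. Applying \eqref{eq:upper} at $\sigma$ gives
\[
 \PP(S_t=x)\le Ce^{-|x|^2/(8t)}|x|^{-3}+Ct^{-15}\le Ct^{-3/2}e^{-|x|^2/(8t)}.\qedhere
\]
\end{proof}

\section{The local limit theorem and the Green function}\label{sec:local}

\subsection{Lower bounds}

\begin{proposition}\label{prop:lower}
For every $M\ge1$ there are $c_M>0$ and an integer $D_M$ with the following property. Suppose that $A$ is admissible for $x$, and that $A\cap Q(x,D_M)$ is empty or a segment of the axis $\ZZ e_1$. If $D_M\le|x-y|\le M\sqrt t$ and $x-y\equiv t$, then $\PP_{A,y}(S_t=x)\ge c_Mt^{-3/2}$.
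\end{proposition}

\begin{proof}
We first steer the walk inside a cube $Q(x,r)$, $r\ge2$, whose consumed vertices form at most a segment of the axis. From a fresh vertex with a fresh planar neighbor, the walk can step to that neighbor, step back, and then move up or down. Call this a \emph{hop}. Choose $x'=x\pm e_3$ with nonzero height.

Start anywhere in the cube, and take one vertical step if the starting vertex is consumed. If the height is not that of $x'$, make the second coordinate nonzero by at most one planar step, and hop to that height using neighbors in the directions $\pm e_1$. No vertex at this height is consumed yet, so a planar geodesic leads to $x'$. Hop to $x$, and if $x$ is fresh, hop back to $x'$. The last hop is possible because at most one planar neighbor of a fresh $x$ lies in the segment, and at most two others have been used. Now $x$ and $x'$ are both consumed, and the walk can alternate between them. Hence there is $s_0=s_0(r)$ such that, for every $s\ge s_0$ of the right parity, the walk is at $x$ after $s$ steps with probability at least $(\theta/4)^s$.

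We choose constants $w,r,w',s_1,D_M$ in this order, and put $t'=t-s_0$. Note that $t\ge D_M^2/M^2$ is large. By \eqref{eq:meso}, for large $w$ we have $\EE_{A,y}\phi_w(S_{t'}-x)\ge c_Mt^{-3/2}$. Outside $Q(0,r)$ we have $\phi_w\le Ce^{-cr^2/w}\phi_{2w}$. By \eqref{eq:upper}, a large $r$ therefore gives
\[
 \PP_{A,y}(S_{t'}\in Q(x,r))\ge c_1t^{-3/2},\qquad c_1=c_1(M)>0.
\]
By \eqref{eq:bad}, we can choose $w'\ge r^2$ so that $\GG_{t'}(w')^c$ contributes at most $c_1t^{-3/2}/4$ to this probability. Let $\sigma$ be the first visit to $Q(x,r)$. Two applications of \eqref{eq:cube} give
\begin{align*}
 \PP_{A,y}(\sigma\le t'-s_1,\ S_{t'}\in Q(x,r),\ \GG_{t'}(w'))
 &\le C_{w'}\sum_{u\le t'-s_1}\psi(u+1)(t'-u)^{-3/2}\\
 &\le C_{w'}\bigl(D_M^{-1}+s_1^{-1/2}\bigr)t^{-3/2}.
\end{align*}
For large $s_1$ and $D_M$ it follows that $\PP_{A,y}(t'-s_1<\sigma\le t')\ge c_1t^{-3/2}/2$. At time $\sigma$ the only consumed vertices of the cube are those of $A$. Steer to $x$ in the remaining $t-\sigma\in[s_0,s_0+s_1]$ steps.
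\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}(a)]
If $|x|\ge D_M$, take $A=\varnothing$. Otherwise let the first $2D_M$ steps equal $e_1$, and apply the proposition to the resulting state.
\end{proof}

\subsection{Shifting the endpoint}
The vectors $z_1=e_2-e_1$, $z_2=-e_2-e_1$ and $z_3=e_3-3e_1$ generate the lattice $\{v:v\equiv0\}$. Fix $j\in\{1,2,3\}$ and put $z=z_j$.

\begin{proposition}\label{prop:shift}
As $\min\{t,|x|\}\to\infty$, we have $t^{3/2}|\PP(S_t=x+z)-\PP(S_t=x)|\to0$.
\end{proposition}

We may assume that $x\equiv t$. Consider the step sequences
\begin{gather*}
 \pi_0=(e_1,e_1,e_1,e_1),\qquad \pi_1=(e_2,e_1,e_1,e_1),\\
 \pi_2=(-e_2,e_1,e_1,e_1),\qquad \pi_3=(e_2,-e_2,e_3,e_1).
\end{gather*}
Each can be followed in fresh territory, never decreases the first coordinate, and ends with $e_1$. The displacement of $\pi_j$ is $4e_1+z$. Fix $N$. A \emph{pattern} is a concatenation of $N$ sequences, each equal to $\pi_0$ or $\pi_j$. In fresh territory, the walk follows a pattern of displacement $4Ne_1+nz$ with probability $c_N\kappa(n)$. Here $\kappa$ is a binomial law with parameters $N$ and $p$, and $p\in(0,1)$ depends only on $\theta$ and $j$.

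Fix also large constants $\Lambda$ and $w$. For large $i$ put
\[
 r_i=i!,\qquad T_i=t-r_i^2,\qquad d=d_i=\lfloor r_i/(20\Lambda)\rfloor,\qquad X_u=S_u-x.
\]
A time $u\in[T_i,T_i+r_i^2/2]$ is \emph{eligible at stage $i$} if
\[
 X_u\in[-4d,-3d]\times[-d,d]^2,\qquad X_u^1\in8N\ZZ,\qquad
 \cR_u\cap\bigl(S_u+[0,10d]\times[-5d,5d]^2\bigr)=\varnothing.
\]
An \emph{attempt} started at $u$ remains \emph{alive} as long as the walk follows some pattern during $[u,u+4N]$ and afterwards stays in the box
\begin{equation}\label{eq:box}
 S_{u+4N}+[0,8d]\times[-3d,3d]^2.
\end{equation}
Once the pattern is completed, this box is entirely fresh, and it contains $Q(x,d)$. We start an attempt at every eligible time at which no earlier attempt of stage $i$ is alive. Thus at most one is alive at any time. Let $E_i$ be the event that an attempt of stage $i$ is alive at time $t$, and $E_i'\supset E_i$ the event that one is alive at time $T_{i-1}$.

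Let $x'\in\{x,x+z\}$, and let $\GG,\HH$ refer to the target $x'$. Call stage $i$ \emph{good} if
\[
 |X_{T_i}|\le\Lambda r_i,\qquad \cR_{T_i}\cap Q(x,20d_i)=\varnothing,\qquad\text{and }\HH_{T_i}(w)\text{ holds}.
\]
For large $i$, the set $\cR_{T_i}$ is then admissible for $x'$.

\begin{lemma}\label{lem:stage}
If $i$ is large in terms of $N,\Lambda,w$, and stage $i$ is good, then
\[
 \PP(E_i,\ S_t=x'\mid\FF_{T_i})\ge\frac{c_{N,\Lambda}}{r_i^3\log r_i}.
\]
\end{lemma}

\begin{proof}
Write $r=r_i$, and allow constants to depend on $N$ and $\Lambda$. By \eqref{eq:column}, with overwhelming probability in $r$ no column gains more than $(\log r)^{5/2}$ vertices after $T_i$. The exceptional probability is negligible in every bound below. Outside the exceptional event, the state at each time in $[T_i,t]$ satisfies the hypothesis of Corollary \ref{cor:clt} with $n=r^2$. The corollary allows arbitrary sequences of states, so the lower bounds it gives are uniform. We guide the walk in three phases.

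\emph{Phase 1.} With probability at least $c$, the process $X$ avoids $[-4d,10d]\times[-6d,6d]^2$ until time $T_i+\lfloor r^2/4\rfloor$, and is then within distance $d/10$ of $(-5d,0,0)$. This follows from Corollary \ref{cor:clt}. Condition on such a path.

\emph{Phase 2.} Let $\sigma_a$ be the first subsequent time at which $X^1=a$. Let $\mathcal T$ be the event that $\sigma_{-2d}\le T_i+r^2/2$ and that $|X^2|,|X^3|\le d$ from the end of Phase 1 until $\sigma_{-2d}$. On $\mathcal T$, the time $\sigma_a$ is eligible for every $a\in[-4d,-3d]\cap8N\ZZ$. For these $a$, let $J_a$ be the event that a pattern starts at $\sigma_a$, and that afterwards $X^1$ reaches $-2d$ before falling below its value at the end of the pattern. Put $Z=\sum_a\ind_{J_a}$.

Since $X^1$ is a martingale with steps in $\{-1,0,1\}$, gambler's ruin gives $\PP(J_a)\le C/d$, and $\PP(J_a\cap J_{a'})\le C/((a'-a)d)$ for $a<a'$. Hence $\EE Z^2\le C\log d$. We claim that
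\begin{equation}\label{eq:Ja}
 \PP(J_a\cap\mathcal T)\ge c/d.
\end{equation}
Then $\EE[Z;\mathcal T]\ge c$, and Cauchy--Schwarz gives $\PP(Z\ge1,\mathcal T)\ge c/\log r$.

To prove the claim, first consider the walk started from $(\varnothing,0)$. Put $m=\lfloor\delta d\rfloor$ with $\delta$ small, let $\sigma$ be the first time with $S^1\in\{-1,m\}$, and let $\sigma'=\min\{\sigma,d^2\}$. Optional stopping and \eqref{eq:cov} give $\PP(S^1_\sigma=m)=1/(m+1)$ and $\EE R_\sigma=2m/\theta$. Divide time into blocks of length $k=\lfloor\sqrt d\rfloor$. With overwhelming probability $\ell(\cR_{d^2})\le(\log k)^4$. Applying Proposition \ref{prop:lln} to each block that starts before $\sigma'$ gives
\[
 \tfrac\rho2\,\EE\sigma'\le\EE R_\sigma+k+o(1).
\]
So $\EE\sigma'\le C\delta d$ for large $d$, with $C$ independent of $\delta$. By Markov's and Doob's inequalities, the events $\{\sigma\ge d^2\}$ and $\{\max_{s\le\sigma'}|S_s|\ge d/4\}$ have probability at most $C\delta/d$. Fixing a small $\delta$, we obtain
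\begin{equation}\label{eq:depth}
 \PP\Bigl(S^1_\sigma=m,\ \sigma<d^2,\ \max_{s\le\sigma}|S_s|<d/4\Bigr)\ge c/d.
\end{equation}

Now return to Phase 2. By Corollary \ref{cor:clt}, with probability at least $c$ the coordinate $X^1$ reaches $a$ within $r^2/16$ steps while $|X^2|,|X^3|\le d/4$. A pattern follows with probability $c_N$. The region ahead is fresh, so the event in \eqref{eq:depth} comes next with probability at least $c/d$. By Corollary \ref{cor:clt} again, with probability at least $c$ the coordinate $X^1$ then reaches $-2d$ within $r^2/16$ steps, without retreating by $m$ and with lateral displacement at most $d/4$. This proves \eqref{eq:Ja}.

\emph{Phase 3.} We show that, from time $\sigma_{-2d}$ on $\mathcal T$, with probability at least $cr^{-3}$ we have $S_t=x'$ and $X$ stays in
\[
 \mathcal B=[-5d/2,2d]\times[-3d/2,3d/2]^2.
\]
Let $\gamma>0$ be small and $s=\lfloor(\gamma d)^2\rfloor$. By Corollary \ref{cor:clt}, with probability at least $c_\gamma$ the process $X$ stays in $\mathcal B$ and $S$ avoids $Q(x',\gamma d)$ until time $t-s$, and $S_{t-s}\in Q(x',2\gamma d)$. The cube $Q(x',\gamma d)$ is then fresh, and $\cR_{t-s}$ is admissible for $x'$ by the bound on column gains. Proposition \ref{prop:lower} with $M=3$ gives $S_t=x'$ with conditional probability at least $c_0s^{-3/2}$, where $c_0$ does not depend on $\gamma$. By \eqref{eq:exit} and \eqref{eq:bad}, paths that leave $Q(x',d)$ contribute at most $C_{w'}d^{-3}+C(w')^{-1/2}s^{-3/2}$, for any $w'\ge w_*$. Choosing $w'$ large and then $\gamma$ small makes this less than $c_0s^{-3/2}/2$.

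It remains to check that $E_i$ occurs when all three phases succeed. Take $a$ such that $J_a$ holds. If an attempt starts at $\sigma_a$, its box \eqref{eq:box} contains the whole path after its pattern. Otherwise an earlier attempt is alive at $\sigma_a$. It started in Phase 2 with $X^1\le a-8N$, so its pattern is complete and its box contains $x+[a,2d]\times[-3d/2,3d/2]^2$. The walk stays in this set from $\sigma_a$ to $t$. In both cases an attempt is alive at time $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shift}]
Fix $\eta>0$. We choose $N,w,\Lambda,i_0,i_1$ in this order, use the stages $i_0\le i\le i_1$, and assume that $t\ge2r_{i_1}^2$ and $|x|\ge r_{i_1}$. Let $B$ be the union of the disjoint events $B_i=E_i\setminus\bigcup_{l>i}E_l'$, and put $f(v)=\PP(B,\ S_t=v)$. We show that $f$ is smooth in the direction $z$, and that it carries almost all the mass at $x$ and $x+z$.

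The event $\bigcup_{l>i}E_l'$ belongs to $\FF_{T_i}$. Decompose $B_i$ according to the starting time $u$ of its surviving attempt, and condition on $\FF_u$. The box \eqref{eq:box} is fresh. Hence the law of the increments after the pattern, killed on leaving the box, is the same for all patterns. It follows that
\[
 f(v)=\sum_n\kappa(n)F(v-nz)
\]
for some function $F\ge0$ and all $v$. By \eqref{eq:upper}, $f\le Ct^{-3/2}$. Since $\max\kappa\ge1/(N+1)$, also $F\le CNt^{-3/2}$. For $|n-pN|\le N^{2/3}$ we have $|\kappa(n+1)-\kappa(n)|\le CN^{-1/3}\kappa(n)$, and the other differences have total size at most $Ce^{-cN^{1/3}}$. Thus, for large $N$,
\begin{equation}\label{eq:fsmooth}
 |f(x+z)-f(x)|\le CN^{-1/3}t^{-3/2}\le\eta t^{-3/2}.
\end{equation}

Next fix $x'\in\{x,x+z\}$ and put $\Pi(E)=t^{3/2}\PP(E,\ S_t=x',\ \HH_t(w))$. By \eqref{eq:bad}, we can choose $w$ so that $t^{3/2}\PP(S_t=x',\HH_t(w)^c)\le\eta$. It remains to show that $\Pi(B^c)\le C\eta$.

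Let $1\le s\le t/2$ and $\lambda\ge2$. Condition at time $t-s$, and use \eqref{eq:upper} and \eqref{eq:exit} with $D_y=\max\{|y-x'|,\lambda\sqrt s\}$. This gives
\begin{equation}\label{eq:tail}
 \Pi\Bigl(\max_{t-s\le u\le t}|S_u-x'|\ge\lambda\sqrt s\Bigr)
 \le C_w\sum_{y\in\ZZ^3}D_y^{-3}e^{-cD_y^2/s}\le C_we^{-c\lambda^2}.
\end{equation}
In particular $\Pi(|X_{T_i}|>\Lambda r_i)\le C_we^{-c\Lambda^2}$.

Let $\sigma$ be the first visit to $Q(x,20d)$, where $d=d_i$. After $\sigma$, the walk stays in $Q(x,23d)$ for $d^2$ steps with probability at least $1/2$. By \eqref{eq:upper}, $\PP(a\le\sigma<a+d^2)\le Cd^3(a+|x|^2)^{-3/2}$ for every $a\ge0$. Summing over $a\in d^2\ZZ$ and using \eqref{eq:cube} after $\sigma$, we get
\[
 \Pi(\sigma\le T_i)\le C_wt^{3/2}\sum_{u\le T_i}\PP(\sigma=u)(t-u)^{-3/2}
 \le C_w\Bigl(\frac d{|x|}+\frac d{r_i}\Bigr)\le\frac{C_w}\Lambda.
\]
We can therefore choose $\Lambda$ so that $\Pi(\text{stage }i\text{ is not good})\le\eta$ for every $i$.

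On $E_i'\setminus E_i$ the walk leaves $Q(x,d_i)$ during $[T_{i-1},t]$. So \eqref{eq:tail} gives $\Pi(E_i'\setminus E_i)\le C_we^{-ci^2/\Lambda^2}$. Choose $i_0$ so large that these bounds sum to at most $\eta$ and Lemma \ref{lem:stage} applies. If some $E_i'$ occurs, then for the largest such $i$ either $B_i$ or $E_i'\setminus E_i$ occurs. It now suffices to bound $\Pi(\text{no }E_i'\text{ occurs})$.

Put $b_i=1/(i\log i)$ and $\Theta=\sum_{i=i_0}^{i_1}b_i$. By Markov's inequality, outside an event of $\Pi$-mass at most $2\eta$ the good stages have total weight at least $\Theta/2$. If $\PP(S_t=x')=0$ there is nothing to prove. Otherwise let $\mathbb Q=\PP(\,\cdot\mid S_t=x')$ and $p_i=\mathbb Q(E_i'\mid\FF_{T_i})$. At a good stage, \eqref{eq:upper} gives $\PP(S_t=x'\mid\FF_{T_i})\le Cr_i^{-3}$. Lemma \ref{lem:stage} then gives $p_i\ge c_{N,\Lambda}b_i$, since $\log r_i\le i\log i$. On the other hand,
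\[
 \EE_{\mathbb Q}\Bigl[\sum_ip_i\ind_{\{\text{no }E_l'\text{ with }l>i\text{ occurs}\}}\Bigr]
 =\mathbb Q\Bigl(\bigcup_iE_i'\Bigr)\le1.
\]
Hence the event that the good stages have weight at least $\Theta/2$ and no $E_i'$ occurs has $\mathbb Q$-probability at most $C_{N,\Lambda}/\Theta$. Its $\Pi$-mass obeys a bound of the same form, by \eqref{eq:upper}. Since $\sum b_i$ diverges, a large $i_1$ makes it less than $\eta$. Thus $\Pi(B^c)\le4\eta$. Together with \eqref{eq:fsmooth}, this proves the proposition.
\end{proof}

\subsection{Asymptotics}

\begin{proof}[Proof of Theorem \ref{thm:main}(b) and (c)]
Let $\min\{t,|x|\}\to\infty$ with $x\equiv t$. By Proposition \ref{prop:shift}, $\PP(S_t=x+v)-\PP(S_t=x)=o(t^{-3/2})$ for each fixed $v\equiv0$. For fixed $w$, dominated convergence and \eqref{eq:upper} give
\[
 \EE\phi_w(S_t-x)=\sum_{v\equiv0}\phi_w(v)\PP(S_t=x+v)
 =\PP(S_t=x)\sum_{v\equiv0}\phi_w(v)+o(t^{-3/2}).
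\]
By \eqref{eq:meso}, the left side differs from $\phi_t(x)$ by at most $(\eps(w)+o(1))t^{-3/2}$. As $w\to\infty$, the last sum tends to $1/2$ and $\eps(w)\to0$. This proves (b).

Both $\PP(S_t=x)$ and $\phi_t(x)$ are at most $C(t+|x|^2)^{-3/2}$. So the times outside $[\delta|x|^2,|x|^2/\delta]$ contribute at most $C\sqrt\delta/|x|$ to $G(x)$ and to $\int_0^\infty\phi_t(x)\,dt$. Inside this interval we apply (b), where the factor $2$ compensates for parity. Letting $\delta\to0$ gives
\[
 G(x)=\int_0^\infty\phi_t(x)\,dt+o(1/|x|)
 =\frac{1+o(1)}{2\pi\sqrt{\det\Sigma}\,\sqrt{x^{\mathsf T}\Sigma^{-1}x}}.\qedhere
\]
\end{proof}

\end{document}
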